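\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\tr}{tr}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
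\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Fermat equations over real abelian fields for almost all prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Fermat's Last Theorem holds over every real quadratic field, and over every real abelian field not containing $\sqrt3$, for a set of prime exponents of Dirichlet density one. Over $\Q(\sqrt5)$ the previous record was density $5/8$. We also prove the asymptotic Fermat conjecture with coefficients for almost all exponents: if $A,B,C$ are non-zero integers with $\pm A\pm B\pm C\ne0$, then the equation
\[ Ax^p+By^p+Cz^p=0 \]
has non-trivial rational solutions for at most $O_N(y/(\log y)^N)$ primes $p\le y$, for every~$N$.

The proof combines the modular method with local information at auxiliary primes $q=kp+1$. We construct these primes, for $p$ in a prescribed sparse set, by a sieve argument based on a recent bilinear estimate of OpenAI.
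\end{abstract}

\section{\bf Introduction}

In \cite{FS}, Freitas and Siksek proved that Fermat's Last Theorem holds for all large prime exponents over five-sixths of the real quadratic fields. Their argument applies to the equation
\begin{equation}\label{E:fermat}
Ax^p+By^p+Cz^p=0
\end{equation}
over a totally real field $K$, and it succeeds when a certain $S$-unit equation has no troublesome solutions. Here and throughout, $A,B,C$ are non-zero integers satisfying
\begin{equation}\label{E:signs}
\pm A\pm B\pm C\neq 0 \quad\text{for all choices of signs.}
\end{equation}
A solution $(a,b,c)\in K^3$ is called \emph{non-trivial} if $abc\ne0$. We write $\cE=\cE(K;A,B,C)$ for the set of primes $p$ for which \eqref{E:fermat} has a non-trivial solution in $K$. The asymptotic Fermat conjecture predicts that $\cE$ is finite; see \cite{FKS} for $A=B=C=1$, and \cite{DS} for $K=\Q$.

When the $S$-unit equation does have troublesome solutions, some newforms survive the elimination step for every $p$, and much less is known. The basic example is Fermat's equation over $\Q(\sqrt5)$, where the obstruction comes from the golden ratio. In this case Kraus \cite{Kraus} treated the exponents $5\le p<10^7$, and Chen, Efemwonkieke and Sun \cite{CES} treated a set of exponents of Dirichlet density $5/8$. Over $\Q(\sqrt{17})$, they reached density $3/4$. For $K=\Q$, finiteness of $\cE$ is known for various families of coefficients (see \cite{DS}), and Halberstadt and Kraus \cite{HK} obtained a positive density of exponents for all odd pairwise coprime $A,B,C$.

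In this paper, we show that the conjecture holds for almost all exponents, with no hypothesis on $S$-unit equations and without assuming the Eichler--Shimura conjecture.

\begin{theorem}\label{T:main}
Let $K$ be a real abelian number field. If $|A|=|B|=|C|$, suppose that $\sqrt3\notin K$. Then $\cE$ has Dirichlet density zero.
\end{theorem}

For many fields, including $\Q$, $\Q(\sqrt3)$, $\Q(\sqrt5)$, $\Q(\sqrt{17})$ and $\Q(\zeta_r)^+$ for $r\ge5$ prime, we obtain a much stronger bound.

\begin{theorem}\label{T:quant}
Let $K$ be a real subfield of $\Q(\sqrt3,\zeta_m)$, where $\gcd(m,6)=1$. Then, for every $N>0$,
\[ \#\{p\in\cE: p\le y\}\ll_{K,A,B,C,N}\frac{y}{(\log y)^N}. \]
\end{theorem}

\begin{corollary}
Over every real quadratic field, Fermat's Last Theorem holds for a set of prime exponents of Dirichlet density one.
\end{corollary}

Our first step is an elimination criterion. Suppose that $q=kp+1$ is a prime which splits in $K$, with $k$ small. Then a solution to \eqref{E:fermat} forces either a linear relation between $k$-th roots of unity modulo $q$, or a special value of a Hecke eigenvalue above $q$ for one of finitely many newforms. Such auxiliary primes go back to Sophie Germain and Wendt \cite{Wendt}, and Kraus \cite{Kraus} combined them with the modular method over $\Q(\sqrt5)$, one exponent at a time.

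The second step is to show that few primes $q$ have either property. For the first property we use the counting argument of Adleman and Heath-Brown \cite{AHB}, which requires $p$ to be somewhat larger than $q^{2/3}$.

The third step is to find enough primes $q$. The Riemann hypothesis for Dirichlet $L$-functions would not suffice here, since it only reaches moduli $p<q^{1/2}$. Fouvry \cite{Fouvry} showed that a positive proportion of primes $q$ have a factor $p>q^{0.6687}$ in $q-1$. More recently, OpenAI determined the limiting distribution of the large prime factors of $q-1$ \cite{PD}, and constructed primes in progressions for which $q-1$ has a very large prime factor \cite{Artin}. These statements do not allow the large factor to be chosen from a prescribed set such as $\cE$. We show that this can be done, using the Type~II estimate of \cite{PD} and a sieve identity in the spirit of Bombieri's asymptotic sieve \cite{Bombieri}.

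We stress that \cite{PD} is a recent preprint, and that our theorems depend on its Theorem~3.1, which we restate as Theorem~\ref{T:typeII}. The constants in our results are not effective, and we do not prove that $\cE$ is finite.

\section{The elimination step with an auxiliary prime}\label{S:elimination}

In this section and the next, $K$ is any totally real field. To a non-trivial solution $(a,b,c)$ of \eqref{E:fermat}, we attach the Frey curve
\[ E:\ Y^2=X(X-Aa^p)(X+Bb^p), \]
whose invariants are
\[ c_4=16(A^2a^{2p}+ABa^pb^p+B^2b^{2p}),\qquad \Delta_E=16(ABC)^2(abc)^{2p}. \]
Fix a set of integral ideals representing the class group of $K$. We scale each solution so that $a,b,c\in\calO_K$ generate one of these ideals. Let $S$ be the finite set of primes of $K$ which divide $6ABC$ or one of the representatives. The following lemma is standard (compare \cite{FS}).

\begin{lemma}\label{L:modular}
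There is a finite set $\cF$ of Hilbert newforms over $K$ of parallel weight $2$, trivial character and level supported on $S$, with the following properties.
\begin{enumerate}[(i)]
\item For $f\in\cF$ and $\fq\notin S$, we have $a_\fq(f)\in\Z$ and $a_\fq(f)\equiv\Norm(\fq)+1\pmod4$.
\item If $p$ is large and $(a,b,c)$ is a non-trivial solution, then there is $f\in\cF$ such that, for all $\fq\notin S$ not dividing $p$,
\begin{equation}\label{E:cong}
a_\fq(f)\equiv
\begin{cases} a_\fq(E) & \text{if } \fq\nmid abc,\\ \pm(\Norm(\fq)+1) & \text{if } \fq\mid abc,\end{cases}
\pmod p.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
At a prime $\fq\notin S$, the curve $E$ has good reduction if $\fq\nmid abc$. Otherwise it has multiplicative reduction, and $p\mid v_\fq(\Delta_E)$. For $p$ large, no prime above $p$ lies in $S$.

By \cite[Theorem 5]{FLHS}, elliptic curves over $K$ are modular, apart from those with $j$-invariant in a finite set. If $j(E)$ lies in this set, then $(a/c)^p$ and $(b/c)^p$ lie in a finite set independent of $p$. For $p$ large this forces $a/c$ and $b/c$ to be roots of unity in $K$, hence $\pm1$, contradicting \eqref{E:signs}. So $E$ is modular. Since $E$ is semistable above $p$, the representation $\rhobar_{E,p}$ is irreducible for $p$ large, by \cite[Theorem 6]{FS} applied over the Galois closure of $K$.

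Level lowering \cite[Theorem 7]{FS} now gives a newform $f$, of level supported on $S$, such that \eqref{E:cong} holds modulo a prime $\lambda\mid p$ of its field of coefficients. The conductor exponents of elliptic curves over $K$ are bounded, so $f$ belongs to a finite set independent of $p$. Let $\cF$ consist of the members of this set which satisfy (i).

Suppose that $f\notin\cF$, and fix a prime $\fq\notin S$ at which (i) fails. As $E$ has full $2$-torsion and $\Norm(\fq)$ is odd, the right side of \eqref{E:cong} is an integer $t\equiv\Norm(\fq)+1\pmod 4$ with $|t|\le\Norm(\fq)+1$. Thus $a_\fq(f)-t$ is non-zero, takes finitely many values, and is divisible by $\lambda$ unless $\fq\mid p$. This bounds $p$.
\end{proof}

We now define two sets of rational primes. For $k\ge1$, let
\[ R_k=\prod (A\zeta+B\zeta'+C), \]
where the product runs over the pairs of $k$-th roots of unity for which the factor is non-zero. This is a non-zero rational integer. Let $\cQ(x)$ be the set of primes $q\in(x,2x]$ which divide $R_k$ for some $k\le 2x^{0.33}$.

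Let $\cT$ be the set of primes $q$ for which there are a form $f\in\cF$ and a prime $\fq\notin S$ of norm $q$ satisfying one of the following conditions:
\begin{enumerate}[(a)]
\item $a_\fq(f)=\pm2$;
\item $|A|=|B|=|C|$, $q\equiv1\pmod3$, and $4q-a_\fq(f)^2$ is three times a square.
\end{enumerate}

\begin{proposition}\label{P:criterion}
Let $x$ be large, and let $q\in(x,2x]$ be a prime which is the norm of a prime $\fq$ of $K$. If $q-1$ has a prime factor $p\in\cE$ with $p>x^{0.67}$, then $q\in\cQ(x)\cup\cT$.
\end{proposition}

\begin{proof}
Write $q=kp+1$, so that $k\le2x^{0.33}$. As $x$ is large, we have $\fq\notin S$ and $p>4\sqrt q$. Let $(a,b,c)$ be a non-trivial solution with exponent $p$, and let $f$ be as in Lemma~\ref{L:modular}. We have $|a_\fq(f)|\le2\sqrt q$ by \cite{Blasius}.

If $\fq\mid abc$, then \eqref{E:cong} gives $a_\fq(f)\equiv\pm2\pmod p$. Hence $a_\fq(f)=\pm2$, and $q\in\cT$.

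Suppose that $\fq\nmid abc$. Then $(a/c)^p$ and $(b/c)^p$ reduce to $k$-th roots of unity in $\F_q$. Choose a prime of $\Q(\zeta_k)$ above $q$, and lift them to $k$-th roots of unity $\zeta,\zeta'$. This prime divides $A\zeta+B\zeta'+C$. So either $q\mid R_k$, in which case $q\in\cQ(x)$, or
\[ A\zeta+B\zeta'+C=0. \]
In the latter case, the identity $|A\zeta+C|^2=B^2$ shows that $\zeta$ has rational real part, and the same holds for $\zeta'$. By \eqref{E:signs}, they are not real, so they generate the same field $\Q(i)$ or $\Q(\zeta_3)$. Comparing real and imaginary parts, we find that $A\zeta/C$ and $B\zeta'/C$ are the two primitive cube roots of unity. It follows that $|A|=|B|=|C|$, that $3\mid k$, and that $\fq\mid c_4$.

The reduction of $E$ is therefore an ordinary curve with $j$-invariant $0$, so $4q-a_\fq(E)^2$ is three times a square. Finally, $a_\fq(f)=a_\fq(E)$, since these integers are congruent modulo $p$ and differ by at most $4\sqrt q$. Thus $q\in\cT$.
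\end{proof}

\section{Counting the auxiliary primes which fail}\label{S:counting}

In this section, we show that both sets in Proposition~\ref{P:criterion} are small.

\begin{lemma}\label{L:wendt}
We have $\#\cQ(x)\ll x^{0.99}$.
\end{lemma}

\begin{proof}
Since $|R_k|\le(|A|+|B|+|C|)^{k^2}$, the integer $R_k$ has $O(k^2)$ prime factors. Now sum over $k\le2x^{0.33}$.
\end{proof}

\begin{lemma}\label{L:thin}
The set $\cT$ contains no prime $q\equiv11\pmod{12}$. Moreover, $\cT$ has natural density zero, except possibly when $|A|=|B|=|C|$ and $\sqrt3\in K$.
\end{lemma}

\begin{proof}
If $q\equiv11\pmod{12}$, then $4\mid a_\fq(f)$ by Lemma~\ref{L:modular}(i), and $q\not\equiv1\pmod 3$. So neither (a) nor (b) holds.

For the second statement, fix $f\in\cF$, and let $\rho$ be an $\ell$-adic representation attached to it. Either $f$ has complex multiplication, or the image of $\rho$ is Zariski dense in $\GL_2$ (see \cite[Appendix B]{Nek}).

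Suppose first that the image is Zariski dense. Let $\rho_0$ be the $\ell$-adic representation of $G_K$ attached to $Y^2=X^3+1$, and let $H$ be the Zariski closure of the image of $\rho\times\rho_0$. As $\rho_0$ is potentially abelian, $H$ contains $\SL_2\times\{1\}$. Under (b), the eigenvalues of $\rho(\Frob_\fq)$ are conjugate elements of $\Z[\zeta_3]$ of norm $q$, so they agree with those of $\rho_0(\Frob_\fq)$ up to sixth roots of unity. Hence, under (a) or (b), the image $(h,h_0)$ of $\Frob_\fq$ satisfies
\[ (\tr(h)^2-4)\,(\tr(h^6)-\tr(h_0^6))=0. \]
This function does not vanish identically on any coset of $\SL_2\times\{1\}$, so it does not vanish on any component of $H$. By the $\ell$-adic Chebotarev theorem \cite[Theorem 3]{Rajan}, the primes in question have density zero.

Suppose now that $f$ is induced from an algebraic Hecke character $\psi$ of a CM quadratic extension $K'/K$. If $\fq\notin S$ is inert in $K'$, then $a_\fq(f)=0$, so neither (a) nor (b) holds. Also $\Norm(\fq)\equiv3\pmod4$ for such $\fq$, by Lemma~\ref{L:modular}(i). So the primes inert in $K'$ are inert in $K(i)$, up to finitely many, and $K'=K(i)$ by Chebotarev's theorem.

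Since $f$ has rational eigenvalues, every Galois conjugate of the values of $\psi$ gives either $\psi$ or its conjugate under $\operatorname{Gal}(K'/K)$. So $\psi$ takes values in an imaginary quadratic field $M=\Q(\sqrt{-d})$. The CM type of $\psi$ is then a non-empty proper subset of $\operatorname{Hom}(K',\Qbar)$ stable under $G_M$, which forces $M\subset K'$. If $\fq$ has norm $q$ and splits in $K'$, then $4q-a_\fq(f)^2$ is $d$ times a rational square. Condition (a) thus implies that $q-1$ is $d$ times a rational square, which holds for $O(\sqrt x)$ primes $q\le x$. Condition (b) implies that $\sqrt{-3}\in K(i)$, that is, $\sqrt3\in K$.
\end{proof}

\section{A sieve argument with a prescribed large factor}\label{S:sieve}

The goal of this section is to prove the following result. From now on, we write $L=\log x$.

\begin{proposition}\label{P:primes}
Fix an even integer $g\geq 2$ and a number $N>0$. There is a constant $c_0>0$ such that the following holds for all large $x$. Let $\cB$ be any set of primes in $(x^{0.7},x^{0.9}]$ with $\sum_{p\in\cB}1/p\ge L^{-N}$. Then the number of primes $q\in(x,2x]$ of the form
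\[ q=gkp+1,\qquad p\in\cB,\quad\gcd(k,6)=1, \]
is at least $c_0\,\dfrac xL\displaystyle\sum_{p\in\cB}\frac1p$.
\end{proposition}

We first recall the bilinear estimate that we need. The letter $\varpi$ denotes a prime, $\tau$ is the divisor function, and $\Lambda$ is the von Mangoldt function. Put
\[ W=\exp(L^{0.24}),\qquad V=\prod_{\varpi\le W}(1-1/\varpi). \]
A positive integer is \emph{rough} if it has no prime factor at most $W$, and $R$ is the indicator function of the rough integers. Given an integer $J\geq1$ and fixed numbers $0.1<\nu_1<\dots<\nu_J<0.2$, let $\cP_i$ be the set of primes in $[\exp(L^{\nu_i}),\exp(2L^{\nu_i})]$. We call the primes in these sets \emph{marked}. Let $\omega_i(h)$ be the number of primes of $\cP_i$ dividing $h$, and put
\[ V_i=\sum_{\varpi\in\cP_i}\frac1\varpi=\log2+o(1),\qquad
\cW(h)=\prod_{i=1}^J\frac{2^{1-\omega_i(h)}\,\omega_i(h)}{V_i}. \]
Note that $0\le\cW(h)\le2^J$ for $x$ large. The next statement is the case $q=1/2$, $v=0$, $C=1$ of \cite[Theorem 3.1]{PD}.

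\begin{theorem}[OpenAI]\label{T:typeII}
Fix $\delta,D>0$, and let $J$ be sufficiently large in terms of $\delta$ and $D$. Let $F$ be any function on the positive integers such that $|F|\le1$ and $F(\varpi h)=F(h)$ for all marked primes $\varpi$. Suppose that $H,H'\ge x^\delta$ and $HH'\asymp x$. Let $I\subset[H,2H]$ be an interval, and let $|\beta_l|\le1$ be supported on rough integers in $[H',2H']$. Then
\[ \sum_{m\in I}\sum_l\Big(\one_{m\ \mathrm{prime}}-\frac{R(m)}{V\log m}\Big)\beta_l\,F(ml-1)\,\cW(ml-1)\ll xL^{-D}. \]
The implied constant depends only on the fixed parameters.
\end{theorem}

We take $F$ to be the indicator function of the integers $gkp$ with $p\in\cB$ and $\gcd(k,6)=1$. For $x$ large, no marked prime divides $6g$ or belongs to $\cB$, so $F$ has the required invariance. Define
\[ w_n=F(n-1)\,\cW(n-1)\,\one_{x<n\le2x},\qquad \cA(\phi)=\sum_nw_n\phi(n). \]
An integer $n\le2x$ has at most one representation $n=gkp+1$ with $p\in\cB$, and then $\cW(n-1)=\cW(k)$.

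We begin with the distribution of $w_n$ on multiples of small integers. Put $\theta=1/40$. Let $\gamma$ be the multiplicative function which vanishes when $\gcd(d,g)>1$, and is otherwise given by $\gamma(d)=1/d$ if $3\nmid d$ and $\gamma(d)=3/(2d)$ if $3\mid d$.

\begin{lemma}\label{L:typeI}
There is a number $X\asymp_{g,J}x\sum_{p\in\cB}1/p$ such that the remainders $r_d=\sum_{d\mid n}w_n-\gamma(d)X$ satisfy
\[ \sum_{d\le x^\theta}\tau(d)|r_d|\ll xL^{-D}\quad\text{for every fixed } D. \]
\end{lemma}

\begin{proof}
In this proof, the implied constants may depend on $J$. By M\"obius inversion, $\cW(k)=\sum_{e\mid k}\xi(e)$, where $\xi$ is supported on squarefree products of marked primes and $|\xi(e)|\le2^J\tau(e)$. In particular, $\sum_e|\xi(e)|/e\ll1$.

The number $\kappa=\sum_e\xi(e)/e$ is the expected value of $\cW$ when each marked prime $\varpi$ is present independently with probability $1/\varpi$. Considering the event that $\omega_i=1$ for all $i$, we get $\kappa\ge\prod_{\varpi\text{ marked}}(1-1/\varpi)\gg1$. We put
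\[ X=\frac{\kappa x}{3g}\sum_{p\in\cB}\frac1p. \]

A product $e>x^\theta$ of marked primes has more than $j_0=\theta L^{0.8}/2$ factors. Hence, with $e$ running over such squarefree products,
\begin{equation}\label{E:tail}
\sum_{e>x^\theta}\frac{\tau(e)}e\le\sum_{j>j_0}\frac{(2V_1+\dots+2V_J)^j}{j!}\ll\exp(-L^{0.7}).
\end{equation}
So $n-1$ has a divisor of this kind for only $O(x\exp(-L^{0.7}))$ integers $2\le n\le2x$. The contribution of the terms $e>x^\theta$ to the sum in the lemma is $\ll\sum\tau(n)^2\tau(n-1)^2$, taken over these $n$. By H\"older's inequality and the usual bounds for moments of $\tau$, this is $O(xL^{-D})$.

Now let $d,e\le x^\theta$ and $p\in\cB$, so that $p\nmid d$. By the Chinese remainder theorem, the number of $k$ with
\[ x<gkp+1\le2x,\qquad \gcd(k,6)=1,\qquad e\mid k,\qquad d\mid gkp+1 \]
is $\one_{\gcd(d,e)=1}\,\gamma(d)x/(3gpe)+O(1)$. The error terms contribute $O(x^{0.9+2\theta+o(1)})$ in total. In the main term, \eqref{E:tail} gives
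\[ \sum_{e\le x^\theta,\ \gcd(d,e)=1}\frac{\xi(e)}e
=\kappa+O\Big(\exp(-L^{0.7})+\sum_{\varpi\mid d,\ \varpi\text{ marked}}\frac1\varpi\Big)
=\kappa+O\big(L\exp(-L^{0.1})\big). \]
Since $\sum_{d\le x^\theta}\tau(d)\gamma(d)\ll L^2$, the lemma follows.
\end{proof}

For $\sigma\ge0$ and $z\ge W$, we define
\[ G_\sigma(n)=R(n)\prod_{\varpi\mid n}(1-\varpi^{-\sigma}),\qquad
G_{\sigma,z}(n)=R(n)\prod_{\varpi\mid n,\ \varpi\le z}(1-\varpi^{-\sigma}), \]
so that $0\le G_\sigma\le G_{\sigma,z}\le1$. Note that $G_{\sigma,W}=R$, and that $G_{0,z}$ is the indicator function of the integers with no prime factor at most $z$. We also put
\[ \Pi(\sigma,z)=V\prod_{W<\varpi\le z}(1-\varpi^{-1-\sigma}),\qquad
\fS=\prod_{\varpi\mid6g}\frac{1-\gamma(\varpi)}{1-1/\varpi}>0. \]

\begin{lemma}\label{L:fundamental}
Let $l\le x^{\theta/2}$ be rough, let $W\le z\le x^{\theta/2}$, and put $u=\theta L/(2\log z)$. Then
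\[ \sum_mw_{lm}G_{\sigma,z}(m)=\frac{\fS X}l\,\Pi(\sigma,z)\big(1+O(e^{-u})\big)+O(E_l), \]
with absolute implied constants. Here $E_l$ is independent of $\sigma$ and $z$, and $\sum_lE_l\ll xL^{-D}$ for every fixed $D$.
\end{lemma}

\begin{proof}
Put $E_l=\sum_{d\le x^{\theta/2}}|r_{ld}|$, so the last claim follows from Lemma~\ref{L:typeI}. We have $\gamma(ld)=\gamma(d)/l$, since $l$ is rough. For any set $\cP$ of primes at most $z$, the fundamental lemma of the sieve \cite[Fundamental Lemma 6.3]{IK} shows that the sum of $w_{lm}$ over the $m$ with no factor in $\cP$ is
\[ \frac Xl\prod_{\varpi\in\cP}(1-\gamma(\varpi))\,\big(1+O(e^{-u})\big)+O(E_l). \]
Now choose $\cP$ at random, including every $\varpi\le W$, and including each $\varpi\in(W,z]$ independently with probability $\varpi^{-\sigma}$. The probability that $m$ has no factor in $\cP$ is $G_{\sigma,z}(m)$. Taking expectations gives the result.
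\end{proof}

We will detect primes by differentiating $G_\sigma$ with respect to $\sigma$. The Dirichlet series of $G_\sigma$ is $Z(t)/Z(t+\sigma)$, where $Z(t)=\sum R(n)n^{-t}$. Therefore
\[ \frac{\partial}{\partial\sigma}G_\sigma(n)=\sum_{ml=n}\Lambda(m)R(m)m^{-\sigma}G_\sigma(l),\qquad
R(n)=\sum_{ml=n}R(m)m^{-\sigma}G_\sigma(l). \]
Writing $\Delta(m)=R(m)(\Lambda(m)-1/V)$, we obtain the identity
\begin{equation}\label{E:identity}
\frac{\partial}{\partial\sigma}G_\sigma(n)-\frac{R(n)}V=\sum_{ml=n}\Delta(m)m^{-\sigma}G_\sigma(l).
\end{equation}
The next lemma shows that only the term $l=1$ matters on average.

\begin{lemma}\label{L:bilinear}
Fix $s\ge1$ and $0<\delta\le\min(\theta/2,1/s)$, and let $J$ be sufficiently large in terms of $\delta$ and $N$. Then $\cA(|\Delta|)\ll X$ and, uniformly for $0\le\sigma\le s/L$,
\[ \sum_{m\ge1,\ l>1}w_{ml}\,\Delta(m)m^{-\sigma}G_\sigma(l)=O_{g,s}(\delta X)+o(X). \]
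The constant in the first error term is independent of $\delta$ and $J$.
\end{lemma}

\begin{proof}
Recall that $X\gg_{g,J}xL^{-N}$, so any error which is $O(xL^{-N-1})$ is $o(X)$. Put $z=x^{\theta/2}$. We split the sum into three ranges.

\emph{The range $1<l\le x^\delta$.} We have $|\Delta(m)|\le\Lambda(m)R(m)+R(m)/V$. Proper prime powers $m$ contribute $O(x^{3/4})$ in total. A prime $m$ in this range exceeds $z$, so $\Lambda(m)\ll L\,G_{0,z}(m)$. Since $\Pi(0,z)\ll1/L$ and $\Pi(0,W)=V$, Lemma~\ref{L:fundamental} shows that the other $m$ satisfy
\[ \sum_mw_{ml}|\Delta(m)|\ll_g X/l+LE_l \]
for each rough $l\le x^\delta$. The case $l=1$ gives $\cA(|\Delta|)\ll X$. Next, using $1-\varpi^{-\sigma}\le\sigma\log\varpi$, we get
\[ \sum_{1<l\le x^\delta}\frac{G_\sigma(l)}l\le\prod_{\varpi\le x^\delta}\Big(1+\frac{\sigma\log\varpi}{\varpi-1}\Big)-1\ll s\delta. \]
So this range contributes $O_g(s\delta X)+o(X)$.

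\emph{The range $m\le x^\delta$.} By Mertens' estimates,
\[ \Pi(\sigma,z)\le\prod_{\varpi\le z}\Big(1-\frac1\varpi+\frac{\sigma\log\varpi}\varpi\Big)\ll_s\frac1L. \]
As $G_\sigma\le G_{\sigma,z}$, Lemma~\ref{L:fundamental} gives $\sum_lw_{ml}G_\sigma(l)\ll_{g,s}X/(mL)+E_m$ for rough $m\le x^\delta$. Moreover,
\[ \sum_{m\le x^\delta}\frac{|\Delta(m)|}m\le\sum_{m\le x^\delta}\frac{\Lambda(m)}m+\prod_{\varpi\le x^\delta}\Big(1-\frac1\varpi\Big)^{-1}\ll\delta L. \]
So this range contributes $O_{g,s}(\delta X)+o(X)$.

\emph{The range $m,l>x^\delta$.} The values of $\Lambda$ at proper prime powers contribute $O(x^{1-\delta/3})$. After removing them, $\Delta(m)$ becomes
\[ \Big(\one_{m\text{ prime}}-\frac{R(m)}{V\log m}\Big)\log m. \]
Put $\eta=L^{-N-3}$, and divide the ranges of $m$ and $l$ into intervals of the form $(H,(1+\eta)H]$, starting from $x^\delta$. Only $O(L\eta^{-2})$ of the resulting boxes meet the region $x<ml\le2x$.

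In a box which meets this region but is not contained in it, $ml$ lies within $O(\eta x)$ of $x$ or of $2x$. Since $|\Delta|\ll L$, Dirichlet's divisor estimate shows that all such boxes together contribute $O(\eta xL^2)=O(xL^{-N-1})$.

In a box contained in the region, we have $w_{ml}=F(ml-1)\cW(ml-1)$. We remove the factor $m^{-\sigma}\log m$ by partial summation, at the cost of a factor $O(L)$, and apply Theorem~\ref{T:typeII} with $\beta_l=G_\sigma(l)$ and $D=3N+9$. These boxes contribute $O(L\eta^{-2}\cdot L\cdot xL^{-D})=O(xL^{-N-1})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:primes}]
Let $s$ be a large constant, and let $\delta$ and $J$ be as in Lemma~\ref{L:bilinear}. We multiply \eqref{E:identity} by $Lw_n$, sum over $n$, and integrate over $0\le\sigma\le s/L$. For $x<n\le2x$, we have
\[ G_0(n)=0,\qquad L\int_0^{s/L}n^{-\sigma}\,d\sigma=1-e^{-s}+o(1). \]
By Lemma~\ref{L:bilinear}, we obtain
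\begin{equation}\label{E:integrated}
L\,\cA(G_{s/L})-s\,\frac{\cA(R)}V=(1-e^{-s})\Big(\cA(\Lambda R)-\frac{\cA(R)}V\Big)+O_{g,s}(\delta X)+o(X).
\end{equation}
Lemma~\ref{L:fundamental} with $l=1$ and $z=W$ gives $\cA(R)/V=\fS X(1+o(1))$.

To evaluate $\cA(G_\sigma)$ at $\sigma=s/L$, we take $z=x^{1/\sqrt s}$, so that $u=\theta\sqrt s/2$. Since $\sigma\log W=o(1)$ and $\sum_{\varpi>z}\varpi^{-1-\sigma}\ll e^{-\sqrt s}$, we have
\[ \Pi(\sigma,z)=(1+o(1))\prod_{\varpi\le z}(1-\varpi^{-1-\sigma})
=\frac{1+O(e^{-\sqrt s})+o(1)}{\zeta(1+\sigma)}
=\frac sL\big(1+O(e^{-\sqrt s})+o(1)\big). \]
An integer $n\le2x$ has at most $2\sqrt s$ prime factors $\varpi>z$, and each satisfies $\varpi^{-\sigma}\le e^{-\sqrt s}$. Hence $G_\sigma(n)=G_{\sigma,z}(n)(1+O(\sqrt s\,e^{-\sqrt s}))$. By Lemma~\ref{L:fundamental},
\[ L\,\cA(G_{s/L})=\fS X\big(s+O(s^{3/2}e^{-\theta\sqrt s/2})+o(1)\big), \]
with an absolute implied constant. Substituting in \eqref{E:integrated}, we find that
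\[ \cA(\Lambda R)=\fS X\big(1+O(s^{3/2}e^{-\theta\sqrt s/2})+O_{g,s}(\delta)+o(1)\big). \]

We now choose $s$ large, then $\delta$ small, and then $J$ as required by Lemma~\ref{L:bilinear}. For $x$ large, this gives $\cA(\Lambda R)\ge\fS X/2$. Proper prime powers contribute $o(X)$, and each prime contributes at most $2^J\log 2x$. So there are $\gg X/L$ primes $q$ with $w_q\ne0$, as desired.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

Let $m$ be a positive integer, and put
\[ \cB=\cE\cap(x^{0.7},x^{0.9}],\qquad b(x)=\sum_{p\in\cB}\frac1p. \]
In both proofs, we apply Proposition~\ref{P:primes} to this set, with $g=2m$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $m$ such that $K\subset\Q(\zeta_m)$. Suppose that $x$ is large and $b(x)\ge1/L$. Proposition~\ref{P:primes} provides at least $c_0b(x)x/L$ primes $q\in(x,2x]$ such that $q\equiv1\pmod m$ and $q-1$ has a factor in $\cB$. These primes split in $K$, so they lie in $\cQ(x)\cup\cT$ by Proposition~\ref{P:criterion}. By Lemmas~\ref{L:wendt} and~\ref{L:thin}, their number is $o(x/L)$. We conclude that $b(x)\to0$ as $x\to\infty$.

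The primes up to $y$ are covered by $O(\log\log y)$ consecutive intervals of the form $(x^{0.7},x^{0.9}]$. Hence $\sum_{p\in\cE,\,p\le y}1/p=o(\log\log y)$, so $\cE$ has Dirichlet density zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:quant}]
Let $m$ be as in the statement. Suppose that $x$ is large and $b(x)\ge L^{-N}$. Proposition~\ref{P:primes} provides at least $c_0xL^{-N-1}$ primes $q=2mkp+1$ in $(x,2x]$, with $p\in\cB$ and $\gcd(k,6)=1$. As $mkp$ is coprime to $6$, they satisfy $q\equiv11\pmod{12}$. In particular, they split in $\Q(\sqrt3,\zeta_m)$, and hence in $K$.

By Lemma~\ref{L:thin}, none of these primes lies in $\cT$. So they all lie in $\cQ(x)$ by Proposition~\ref{P:criterion}, contradicting Lemma~\ref{L:wendt}. Thus $b(x)<L^{-N}$ for all large $x$. Taking $x=y^{5/4}$, we see that $\cE$ has $O(y/(\log y)^N)$ elements in $(y,2y]$. The theorem follows by summing over dyadic intervals.
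\end{proof}

\begin{remark}
The hypothesis on $\sqrt3$ in Theorem~\ref{T:main} is used only in Lemma~\ref{L:thin}. It could be removed by taking $q\equiv-1\pmod{12m}$, but this congruence cannot be imposed through a function $F$ with the invariance required by Theorem~\ref{T:typeII}. Character twists of the kind used in \cite{Artin} should allow it. We have not carried this out.
\end{remark}

\section{A remark on local obstructions and on non-abelian fields}

We end with two further applications of the same arguments. Halberstadt and Kraus \cite{HK} conjectured that, if $A,B,C$ satisfy no non-trivial linear relation with coefficients in $\{0,\pm1\}$, then the curve \eqref{E:fermat} has a local obstruction for all large $p$. We obtain this for almost all $p$, over any abelian field, real or not.

\begin{theorem}
Let $K$ be an abelian number field, and suppose that $|A|,|B|,|C|$ are pairwise distinct and satisfy \eqref{E:signs}. Then, for all but $O_N(y/(\log y)^N)$ primes $p\le y$, the projective curve \eqref{E:fermat} has no point over some completion of $K$.
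\end{theorem}

\begin{proof}
Let $K\subset\Q(\zeta_m)$, and let $q=kp+1$ be a prime in $(x,2x]$ with $q\equiv1\pmod{2m}$ and $p>x^{0.7}$. Then $k$ is even. If the curve has points over all completions of $K$, then it has a point over $\F_q$. If no coordinate of this point vanishes, the proof of Proposition~\ref{P:criterion} shows that $q\mid R_k$. Otherwise, $q$ divides the non-zero integer $(A^k-B^k)(B^k-C^k)(C^k-A^k)$. Only $O(x^{0.99})$ primes $q$ satisfy one of these conditions for some $k\le2x^{0.33}$. We conclude from Proposition~\ref{P:primes} as in the proof of Theorem~\ref{T:quant}.
\end{proof}

When $K$ is not abelian, we cannot force the auxiliary prime to have a factor of degree one in $K$. For a generic field, however, most primes have such a factor, and this is enough for a positive density of exponents.

\begin{theorem}
Let $K$ be a totally real field of degree $n\ge3$ whose Galois closure has group $S_n$. Then the set of primes not in $\cE$ has positive lower Dirichlet density.
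\end{theorem}

\begin{proof}
At least $5/8$ of the elements of $S_n$ have a fixed point. So, by Chebotarev's theorem, a proportion at least $5/8+o(1)$ of the primes $q\in(x,2x]$ are norms of primes of $K$. By the Poisson--Dirichlet law \cite[Theorem 1.1]{PD}, the proportion for which $q-1$ has a prime factor $p\in(x^{0.67},x^{0.99}]$ tends to $\log(99/67)>0.39$. Hence $\gg x/L$ primes have both properties.

As $K$ has no quadratic subfield, Lemmas~\ref{L:wendt} and~\ref{L:thin} show that only $o(x/L)$ of them lie in $\cQ(x)\cup\cT$. For the others, $p\notin\cE$ by Proposition~\ref{P:criterion}. By the Brun--Titchmarsh inequality, each $p$ arises from $O(x/(pL))$ primes $q$. Therefore $\sum1/p\gg1$, the sum being over the primes $p\notin\cE$ in $(x^{0.67},x^{0.99}]$. There are $\gg\log\log y$ disjoint intervals of this form below $y$, and the result follows.
\end{proof}

\begin{thebibliography}{99}

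\bibitem{AHB} L. M. Adleman and D. R. Heath-Brown,
{\em The first case of Fermat's last theorem},
Invent. Math. {\bf 79} (1985), 409--416.

\bibitem{Blasius} D. Blasius,
{\em Hilbert modular forms and the Ramanujan conjecture},
Noncommutative geometry and number theory, Aspects Math. {\bf E37}, Vieweg, 2006, 35--56.

\bibitem{Bombieri} E. Bombieri,
{\em The asymptotic sieve},
Rend. Accad. Naz. XL (5) {\bf 1/2} (1975/76), 243--269.

\bibitem{CES} I. Chen, A. Efemwonkieke and D. Sun,
{\em Fermat's Last Theorem over $\Q(\sqrt5)$ and $\Q(\sqrt{17})$},
arXiv:2203.07870.

\bibitem{DS} L. Dieulefait and E. Soto,
{\em Solving $ax^p+by^p=cz^p$ with $abc$ containing an arbitrary number of prime factors},
Mediterr. J. Math. {\bf 18} (2021).

\bibitem{Fouvry} \'E. Fouvry,
{\em Th\'eor\`eme de Brun--Titchmarsh; application au th\'eor\`eme de Fermat},
Invent. Math. {\bf 79} (1985), 383--407.

\bibitem{FKS} N. Freitas, A. Kraus and S. Siksek,
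{\em Class field theory, Diophantine analysis and the asymptotic Fermat's Last Theorem},
Adv. Math. {\bf 363} (2020), 106964.

\bibitem{FLHS} N. Freitas, B. V. Le Hung and S. Siksek,
{\em Elliptic curves over real quadratic fields are modular},
Invent. Math. {\bf 201} (2015), 159--206.

\bibitem{FS} N. Freitas and S. Siksek,
{\em The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields},
Compos. Math. {\bf 151} (2015), 1395--1415.

\bibitem{HK} E. Halberstadt and A. Kraus,
{\em Courbes de Fermat: r\'esultats et probl\`emes},
J. Reine Angew. Math. {\bf 548} (2002), 167--234.

\bibitem{IK} H. Iwaniec and E. Kowalski,
{\em Analytic number theory},
Amer. Math. Soc. Colloq. Publ. {\bf 53}, 2004.

\bibitem{Kraus} A. Kraus,
{\em Sur le th\'eor\`eme de Fermat sur $\Q(\sqrt5)$},
Ann. Math. Qu\'e. {\bf 39} (2015), 49--59.

\bibitem{Nek} J. Nekov\'a\v{r},
{\em Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two},
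Canad. J. Math. {\bf 64} (2012), 588--668.

\bibitem{PD} OpenAI,
{\em The Poisson--Dirichlet law for prime predecessors},
preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{Artin} OpenAI,
{\em Primitive roots for every admissible integer base},
preprint, October 4, 2026, \url{https://github.com/openai/math}.

\bibitem{Rajan} C. S. Rajan,
{\em On strong multiplicity one for $\ell$-adic representations},
Int. Math. Res. Not. (1998), no. 3, 161--172.

\bibitem{Wendt} E. Wendt,
{\em Arithmetische Studien \"uber den ``letzten'' Fermatschen Satz},
J. Reine Angew. Math. {\bf 113} (1894), 335--347.

\end{thebibliography}
\end{document}
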